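\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Simple Lie algebras of polynomial growth]{Simple Lie algebras of polynomial growth\\ and finite depth in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a simple $\Z^N$-graded Lie algebra with real roots whose support lies in a half-space. If $L$ has polynomial growth, or merely one non-trivial graded module of polynomial growth, then $L$ has a finite grading or is of Cartan type. The proof rests on a characterization, which needs no grading, of the Lie algebras of Cartan type among all simple complex Lie algebras of countable dimension and finite Gelfand--Kirillov dimension.
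\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In 1909, \'E.~Cartan \cite{C} found the four series $W_m,S_m,H_m,K_m$ of infinite-dimensional simple Lie algebras of vector fields. In its algebraic form \cite{G,W}, his theorem recognizes an infinite-dimensional simple Lie algebra as soon as one knows a proper subalgebra of finite codimension. In 1968, V.~Kac \cite{K} started to replace this geometric hypothesis by a bound on growth. The program was completed for $\Z$-gradings by O.~Mathieu \cite{M1}: a simple $\Z$-graded Lie algebra of polynomial growth is finite-dimensional, a possibly twisted loop algebra, a Cartan algebra or the Witt algebra.

Much less is known for $\Z^N$-gradings with $N>1$; see the discussion in \cite{AM}. K.~Iohara and O.~Mathieu \cite{IM} treated the case where every multiplicity equals one. Their list contains the lattice Lie algebras $W_\pi$, whose simple cuspidal modules were determined, under a genericity condition, by Y.~Billig and K.~Iohara \cite{BI}. More recently, Mathieu obtained classifications under Noetherian hypotheses, for $\Z^N$-graded algebras in \cite{M2} and for filtered algebras of linear growth in \cite{M3}.

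In this article, we allow arbitrary rank and unbounded multiplicities, and we consider gradings of finite depth, that is, gradings whose support lies in a half-space. For $N=1$, the non-negative part then has finite codimension and Cartan's theorem applies at once. For $N>1$, this argument is not available. For instance, the vector fields on $(\C^*)^a\times\C^b$, with $a,b\geq1$, form a $\Z^{a+1}$-graded Lie algebra of finite depth in which the non-negative part has infinite codimension. Its subalgebras of finite codimension come from points of the variety, and they are not graded. The problem is therefore to produce a point from a growth condition.

We do this for an arbitrary Lie algebra. Suppose that a simple Lie algebra $L$ acts on a module of Gelfand--Kirillov dimension $d<\infty$. We prove that either $L$ has a proper subalgebra of codimension at most $2d$, or every product of $n$ generators acts on the ball of radius $n$ as a sum of products of $o(n)$ elements of $L$. For the adjoint module, this gives a necessary and sufficient condition for $L$ to be of Cartan type. Our main theorem follows: a simple $\Z^N$-graded Lie algebra of finite depth and polynomial growth, with real roots, has a finite grading or is of Cartan type. The growth condition may be imposed on any non-trivial graded module instead, so the theorem also applies to algebras which have a non-trivial cuspidal module. Simple Lie algebras with a finite grading were described by E.~Zelmanov \cite{Z}.

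We do not obtain the full analogue of Mathieu's theorem in higher rank. Two cases are not settled here: supports contained in no half-space, and algebras without real roots when the boundary of the half-space contains a lattice direction. Also, we identify the algebras of Cartan type through their completions, and do not list their graded forms.

The central estimate adapts A.~Joseph's commutator proof of Bernstein's inequality (see \cite[Chapter 9]{Co}). Linear forms of finite rank were used in the study of the Witt and Virasoro algebras by A.~Petukhov and S.~Sierra \cite{PS}. The use of real roots, and the distinction between integrable and non-integrable ones, come from \cite{K,M1,IM}.

Section 1 contains the definitions and the statements. Section 2 deals with an ideal of minors in the symmetric algebra. In Section 3, we prove the recognition theorem, and in Section 4 we apply it to gradings with components of arbitrary dimension. The main theorem is proved in Section 5.

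\section{Lie algebras of Cartan type}

The ground field is $\C$. Apart from the complete algebras of \S\ref{sect_Cartan}, all Lie algebras have at most countable dimension.

\subsection{Cartan's theorem}\label{sect_Cartan}

Let $W_m$ be the Lie algebra of formal vector fields in $m$ variables. Let $S_m$ ($m\geq2$), $H_m$ ($m$ even) and $K_m$ ($m$ odd) be its subalgebras of divergence-free, Hamiltonian and contact fields.

A Lie algebra $L$ is \textbf{of Cartan type in $m$ variables} if it has a homomorphism with dense image to one of these four algebras. When $L$ is simple, such a homomorphism is an embedding.

We use Cartan's theorem in the following form \cite{C,G,W}. Suppose that an infinite-dimensional linearly compact Lie algebra has a maximal open subalgebra of codimension $m$ which contains no non-zero ideal. Then it is one of $W_m,S_m,H_m,K_m$, or the extension of $S_m$ or $H_m$ by the Euler field.

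\begin{prop}\label{prop_Cartan}
Let $L$ be a perfect Lie algebra with a proper subalgebra of codimension at most $m$. Then $L$ has a non-zero finite-dimensional quotient, or it is of Cartan type in at most $m$ variables.
\end{prop}

\begin{proof}
Enlarge the subalgebra to a maximal one $P_0$, and set $P_{j+1}=\{x\in P_j\mid[L,x]\subset P_j\}$. These subalgebras have finite codimension, and their intersection $I$ is the largest ideal contained in $P_0$. If $L/I$ is infinite-dimensional, Cartan's theorem applies to $\varprojlim L/P_j$. The two extensions by the Euler field are excluded because $L$ is perfect.
\end{proof}

The \textbf{rank} of $\eta\in L^*$ is the rank of the form $(x,y)\mapsto\eta([x,y])$. The kernel of this form is a subalgebra. It is proper if $L$ is perfect and $\eta\neq0$.

\subsection{Growth and order}

Let $U_j\subset U(L)$ be the span of the products of at most $j$ elements of $L$. For a subspace $V\subset L$, we write $V^n$ and $V^{\leq n}$ for the spans in $U(L)$ of the products of exactly $n$, and of at most $n$, elements of $V$. The Gelfand--Kirillov dimension of an $L$-module $M$ is
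\[
\GK M=\sup_{V,E}\ \limsup_{n\to\infty}\frac{\log\dim V^{\leq n}E}{\log n},
\]
where $V\subset L$ and $E\subset M$ are finite-dimensional. By $\GK L$ we mean that of the adjoint module.

For $u\in U(L)$ and a subspace $F\subset M$, let $\ord(u,F)$ be the least $j$ such that some element of $U_j$ has the same restriction to $F$ as $u$. We put $\ord(u,F)=-\infty$ if $uF=0$. This quantity is non-decreasing in $F$, and
\[
\ord(u+u',F)\leq\max\{\ord(u,F),\ord(u',F)\}.
\]

\begin{defn}
The module $M$ has \textbf{sublinear order} if, for all finite-dimensional $V\subset L$ and $E\subset M$ and all $c>0$, one has
\[
\ord(u,V^{\leq n}E)\leq cn\qquad\text{for all }u\in V^{\leq n}
\]
when $n$ is large enough.
\end{defn}

For example, a module over an associative algebra has sublinear order over the underlying Lie algebra, since all orders are at most $1$.

\subsection{$\Lambda$-graded Lie algebras}

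Set $\Lambda=\Z^N$. The homogeneous components of $\Lambda$-graded algebras and modules are assumed to be finite-dimensional. A $\Lambda$-graded module $M$ has \textbf{polynomial growth} if $\dim M_\lambda\leq C(1+|\lambda|)^e$ for some constants $C,e\geq0$. In that case $\GK M\leq N+e$. It is \textbf{cuspidal} if one can take $e=0$.

A $\Lambda$-graded Lie algebra $L$ is \textbf{simple graded} if it is not abelian and has no non-zero proper graded ideal. We set $\Supp L=\{\lambda\mid L_\lambda\neq0\}$. We say that $L$ \textbf{has real roots} if some element of $L_0$ acts non-nilpotently on some $L_\lambda$.

A non-zero homomorphism $\pi:L\to X$ from a simple graded Lie algebra is injective on every $L_\lambda$. Hence $x\mapsto\pi(x)\otimes t^{\lambda}$, for $x\in L_\lambda$, is an embedding $L\hookrightarrow X\otimes\C[\Lambda]$.

\subsection{Main results}

\begin{thm}[Main Theorem]\label{thm_main}
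Let $L$ be a simple graded Lie algebra which has a non-trivial $\Lambda$-graded module $M$ with $\GK M=d<\infty$. Let $\ell:\Lambda\to\R$ be an additive map which is bounded below, and not identically zero, on $\Supp L$. Assume that $L$ has real roots or that $\ell$ is injective. Then one of the following holds:
\begin{enumerate}
\item $\ell$ is bounded on $\Supp L$, and the generalized eigenspaces of some element of $L_0$ form a non-trivial finite $\Z$-grading of $L$;
\item $L$ is of Cartan type in at most $2d$ variables.
\end{enumerate}
\end{thm}

The module $M$ exists whenever $L$ has polynomial growth or has a non-trivial cuspidal module. The proof is based on the following recognition theorem.

\begin{thm}\label{thm_rec}
Let $L$ be a Lie algebra which is generated, as an ideal, by an element $y_0$. Let $M$ be an $L$-module with $\GK M=d<\infty$ which does not have sublinear order. Then there is $\eta\in L^*$ of rank at most $2d$ with $\eta(y_0)\neq0$.
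\end{thm}

\begin{cor}\label{cor_iff}
An infinite-dimensional simple Lie algebra of finite Gelfand--Kirillov dimension is of Cartan type if and only if its adjoint module does not have sublinear order.
\end{cor}

In the next statement, eigenspaces and homogeneous components may have infinite dimension.

\begin{thm}\label{thm_weak}
An infinite-dimensional simple Lie algebra $L$ is of Cartan type in each of the following cases.
\begin{enumerate}
\item $\GK L<\infty$, and $L$ contains an $\fsl_2$-triple $(e,h,f)$ such that $\ad h$ is diagonalizable with infinitely many eigenvalues, whose real parts are bounded below.
\item $L$ has a $\Z$-grading which is bounded below, and a $\Z$-graded module of finite Gelfand--Kirillov dimension on which some homogeneous element of negative degree is not locally nilpotent.
\end{enumerate}
\end{thm}

\section{Minors of the bracket}

In this section and the next one, we prove Theorem \ref{thm_rec} by contradiction. Set $r=\lfloor2d\rfloor+1$ and assume:
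\begin{equation}\label{eq_absurd}
\text{every }\eta\in L^*\text{ of rank less than }r\text{ vanishes at }y_0.
\end{equation}

\subsection{The ideal $J$}

We denote by $t_z$ the image of $z\in L$ in the symmetric algebra $S(L)$. A \textbf{minor} is an element
\[
\Delta=\det\big(t_{[x_i,y_j]}\big)_{1\leq i,j\leq r},\qquad x_1,\dots,x_r,y_1,\dots,y_r\in L.
\]
It is \textbf{defined over} a subspace $V$ if all the $x_i$, $y_j$ and $[x_i,y_j]$ lie in $V$. Let $J\subset S(L)$ be the ideal generated by the minors. For $z\in L$, the derivation $\ad z$ maps a minor to a sum of minors, so it preserves $J$.

\begin{lemma}\label{lemma_Samuel}
There is an integer $a\geq1$ such that, for every $z\in L$, one has $t_z^{ak}\in J^k$ for all sufficiently large $k$.
\end{lemma}

The point is that $a$ does not depend on $z$. The proof uses the asymptotic Samuel function \cite[\S6.9]{HS}, in the spirit of Seidenberg's theorem on derivations and integral closure \cite{S}.

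\begin{proof}
The zeros of $J$ in $L^*$ are the linear forms of rank less than $r$. The Nullstellensatz holds over $\C$ for countably many variables \cite{La}. Hence \eqref{eq_absurd} gives $t_{y_0}^{a_0}\in J$ for some $a_0\geq1$.

For $f\in S(L)$, set
\[
\nu(f)=\lim_{n\to\infty}\frac1n\sup\{k\mid f^n\in J^k\}\in[0,\infty].
\]
The limit exists by superadditivity. We have $\nu(f^n)=n\nu(f)$ and $\nu(fg)\geq\nu(f)+\nu(g)$. The binomial formula gives $\nu(f+g)\geq\min\{\nu(f),\nu(g)\}$, and therefore equality holds when $\nu(f)\neq\nu(g)$.

We claim that $\nu(\partial f)\geq\nu(f)$ for any derivation $\partial$ preserving $J$. Put $f_i=\partial^if/i!$. We may assume $\nu(f_1)<\infty$. Given $\varepsilon>0$, let $i$ be the smallest index at which $\nu(f_i)+\varepsilon i$ is minimal. In the sum
\[
\frac{\partial^{ni}(f^n)}{(ni)!}=\sum_{i_1+\dots+i_n=ni}f_{i_1}\cdots f_{i_n},
\]
every term other than $f_i^n$ has an index smaller than $i$, so its value under $\nu$ exceeds $n\nu(f_i)$. Thus the sum has value $n\nu(f_i)$. It belongs to $J^k$ whenever $f^n$ does. Letting $n\to\infty$, we get $\nu(f_i)\geq\nu(f)$. Hence
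\[
\nu(f_1)+\varepsilon\geq\nu(f_i)+\varepsilon i\geq\nu(f),
\]
which proves the claim.

It follows that $\{z\in L\mid\nu(t_z)\geq1/a_0\}$ is an ideal. It contains $y_0$, so it is $L$. We take $a=2a_0$.
\end{proof}

\subsection{Long monomials}

\begin{cor}\label{cor_monomials}
Let $V_1\subset L$ be finite-dimensional. There are a finite-dimensional space $V\supset V_1$, minors $\Delta_1,\dots,\Delta_s$ defined over $V$, with $s\geq1$, and a constant $C\geq0$ with the following property. Any product of $p$ elements $t_z$, $z\in V_1$, is a linear combination of terms
\[
\Delta_{i_1}\cdots\Delta_{i_m}\,g,\qquad m\geq p/a-C,
\]
where $g$ is a product of $p-rm$ elements $t_z$, $z\in V$.
\end{cor}

\begin{proof}
Let $z_1,\dots,z_h$ be a basis of $V_1$, and choose $k\geq1$ with $t_{z_i}^{ak}\in J^k$ for all $i$. These relations involve finitely many minors and finitely many variables, which determine the $\Delta_j$ and $V$. A monomial of degree $p$ in the $t_{z_i}$ is divisible by a product of at least $p/(ak)-h$ of the elements $t_{z_i}^{ak}$. Since minors are homogeneous of degree $r$, the statement holds with $C=hk$.
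\end{proof}

\section{The recognition theorem}

\subsection{Seminorms}

A \textbf{seminorm} on a complex vector space means here a function with values in $[0,\infty)$ such that
\[
\|0\|=0,\qquad\|cu\|=\|u\|\quad(c\in\C^*),\qquad\|u+u'\|\leq\max\{\|u\|,\|u'\|\}.
\]
On an algebra, $\|Z\|_{\rm op}$ denotes the operator norm of left multiplication by $Z$.

Let $V\subset L$ be finite-dimensional and let $H$ be the subalgebra it generates. The \textbf{length} $|z|$ of $z\in H$ is the least $l$ such that $z$ is a linear combination of brackets of at most $l$ elements of $V$. Thus $|[z,z']|\leq|z|+|z'|$. Fix real numbers $T,\sigma>1$ with
\begin{equation}\label{eq_sigma}
\sigma^{r+1}<T^{1/10},
\end{equation}
and suppose given a seminorm on $U(H)$ such that
\begin{equation}\label{eq_bound}
\|z\|_{\rm op}\leq T\sigma^{|z|}\qquad(z\in H).
\end{equation}

Consider the algebra $\cU=U(H)\otimes S(H)$, in which $S(H)$ is central. For $z\in H$, set $\hat z=z-t_z\in\cU$.

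\begin{lemma}\label{lemma_extension}
The seminorm extends to $\cU$ in such a way that, for all $z\in H$,
\[
\|z\|_{\rm op}\leq T\sigma^{|z|},\qquad\|t_z\|_{\rm op}\leq T\sigma^{|z|},\qquad\|\hat z\|_{\rm op}\leq T^{1/2}\sigma^{|z|}.
\]
\end{lemma}

\begin{proof}
Choose a basis $z_1,z_2,\dots$ of $H$ adapted to the filtration by length, and set $\cU_k=U(H)[t_{z_1},\dots,t_{z_k}]$. Suppose that the seminorm has been extended to $\cU_k$, with the first bound for all $z$ and the third bound for $z_1,\dots,z_k$.

Put $x=z_{k+1}$ and $\beta=T^{1/2}\sigma^{|x|}$. Every element of $\cU_{k+1}$ has a unique expression $\sum_i\hat x^iu_i$ with $u_i\in\cU_k$. Define its seminorm to be $\max_i\beta^i\|u_i\|$. Then $\|\hat x\|_{\rm op}\leq\beta$.

Let $Z$ be either $z\in H$, or $\hat z$ with $z\in\{z_1,\dots,z_k\}$. For $u\in\cU_k$, we have
\[
Z\hat x^iu=\hat x^iZu+\sum_{l=1}^i\binom il\hat x^{i-l}\big((-\ad x)^lz\big)u.
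\]
The $l$-th term of the sum has seminorm at most
\[
\beta^{i-l}\,T\sigma^{l|x|+|z|}\|u\|=T^{1-l/2}\sigma^{|z|}\beta^i\|u\|\leq T^{1/2}\sigma^{|z|}\beta^i\|u\|.
\]
So the bounds already obtained remain valid on $\cU_{k+1}$. Passing to the union, we get the first and the third bounds for all $z$. They imply the second one.
\end{proof}

\subsection{A Bernstein type estimate}

A minor defined over $V$ has operator norm at most $(T\sigma)^r$. We show that a single polynomial relation improves this bound on high powers. Set
\[
\lambda=T^{r-1/10},\qquad b=T^{3/5}.
\]

\begin{prop}\label{prop_Bernstein}
Let $\Delta=\det(t_{[x_i,y_j]})$ be defined over $V$, and let $R\geq0$ be an integer. Let
\[
q=\sum_{|\alpha|\leq R}a_\alpha\,y_1^{\alpha_1}\cdots y_r^{\alpha_r}\in U(H),
\]
where the $a_\alpha\in\C$ are not all zero. Assume that
\begin{equation}\label{eq_null}
\|(\ad x_{i_1})\cdots(\ad x_{i_l})q\|=0\qquad\text{for all }0\leq l\leq R\text{ and all }i_1,\dots,i_l.
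\end{equation}
Then $\|\Delta^mf\|\leq\lambda^mT^{2R}\|f\|$ for all $f\in S(H)$ and $m\geq0$.
\end{prop}

\begin{proof}
Let $(c_{il})$ be the adjugate of the matrix $(t_{[x_l,y_j]})$, so that $\|c_{il}\|_{\rm op}\leq(T\sigma)^{r-1}$. The derivations $D_i=\sum_lc_{il}\ad x_l$ of $\cU$ are $S(H)$-linear, and
\[
D_i\hat y_j=\delta_{ij}\Delta+\sum_lc_{il}\widehat{[x_l,y_j]}.
\]
By Lemma \ref{lemma_extension} and \eqref{eq_sigma},
\begin{align*}
\|\hat y_j\|_{\rm op}&\leq T^{1/2}\sigma<b,\\
\|D_i\hat y_j-\delta_{ij}\Delta\|_{\rm op}&\leq T^{r-1/2}\sigma^r<\lambda,\\
\|D_{i_1}\cdots D_{i_l}\hat y_j\|_{\rm op}&\leq T^{(r-1)l+1}\sigma^{rl+1}<b(\lambda/b)^l\qquad(l\geq2).
\end{align*}
For the last inequality, the ratio of the two sides is
\[
T^{2/5-3l/10}\sigma^{rl+1}\leq(T^{-1/10}\sigma^{r+1})^l<1.
\]
In all three lines, the bound is $b(\lambda/b)^l$, where $l$ is the number of derivations.

Write $\hat y^\alpha=\hat y_1^{\alpha_1}\cdots\hat y_r^{\alpha_r}$ and $D^\gamma=D_1^{\gamma_1}\cdots D_r^{\gamma_r}$. Expand $D^\gamma(\hat y^\alpha)$ by the Leibniz rule, and split each factor $D_i\hat y_j$ into $\delta_{ij}\Delta$ and the remainder. Terms made only of factors $\Delta$ occur only for $\alpha=\gamma$. Hence
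\begin{equation}\label{eq_Leibniz}
D^\gamma(\hat y^\alpha)=\delta_{\alpha\gamma}\,\gamma!\,\Delta^{|\gamma|}+\sum Z\Delta^j,
\end{equation}
where the sum is finite and each of its terms satisfies $0\leq j\leq|\gamma|$ and
\begin{equation}\label{eq_Z}
\|Z\|_{\rm op}<b^{|\alpha|-j}(\lambda/b)^{|\gamma|-j}=\lambda^{|\gamma|-j}\,b^{|\alpha|-|\gamma|}.
\end{equation}

Substituting $y_j=\hat y_j+t_{y_j}$, we get $q=\sum_{|\alpha|\leq R}q_\alpha\hat y^\alpha$, where $q_\alpha$ is a polynomial of degree at most $R$ in the $t_{y_j}$. If $|\alpha|$ is maximal with $a_\alpha\neq0$, then $q_\alpha=a_\alpha$. Therefore the number
\[
\mu=\max_{0\leq i\leq m,\ |\alpha|\leq R}\ \|\Delta^iq_\alpha f\|\,\lambda^{-i}\,b^{|\alpha|}
\]
satisfies $\|\Delta^mf\|\leq\lambda^m\mu$. We may assume $\mu>0$. Let the maximum be attained at $(i,\gamma)$.

Suppose that $i\geq|\gamma|$. By \eqref{eq_null}, the element
\[
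D^\gamma(q)\,\Delta^{i-|\gamma|}f=\sum_\alpha D^\gamma(\hat y^\alpha)\,\Delta^{i-|\gamma|}q_\alpha f
\]
has seminorm zero. Insert \eqref{eq_Leibniz} in the right hand side. The term $\gamma!\,\Delta^iq_\gamma f$ has seminorm $\mu\lambda^ib^{-|\gamma|}$. By \eqref{eq_Z}, each other term satisfies
\[
\|Z\Delta^{j+i-|\gamma|}q_\alpha f\|\leq\|Z\|_{\rm op}\,\mu\,\lambda^{j+i-|\gamma|}\,b^{-|\alpha|}<\mu\lambda^ib^{-|\gamma|}.
\]
So the sum has non-zero seminorm, a contradiction.

Thus $i<|\gamma|\leq R$. Using Lemma \ref{lemma_extension} and \eqref{eq_sigma} again, we obtain
\[
\mu\leq\big((T\sigma)^r/\lambda\big)^R(T\sigma)^R\,b^R\,\|f\|=\big(T^{17/10}\sigma^{r+1}\big)^R\|f\|\leq T^{2R}\|f\|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm_rec}}

\emph{Step 1: the critical rate.}
Given a finite-dimensional $V\subset L$, a \textbf{word} is a finite sequence $w=(z_1,\dots,z_n)$ of elements of the subalgebra generated by $V$. We put $\#w=n$ and $|w|=\sum|z_i|$, and we also write $w$ for the product $z_1\cdots z_n$. For a finite-dimensional $E\subset M$ and an integer $A\geq1$, set
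\[
\theta(V,E,A)=\limsup_{n\to\infty}\frac1n\max\big\{\ord(w,V^{\leq An}E)\ \big|\ \#w=n,\ |w|\leq An\big\}.
\]
Let $\theta$ be the supremum over all $V,E,A$. Clearly $\theta\leq1$.

Since $M$ does not have sublinear order, there are $V$, $E$ and $c>0$ such that, for infinitely many $p$, some product of $n\leq p$ elements of $V$ has order greater than $cp$ on $V^{\leq p}E$. This forces $n>cp$. Hence $\theta\geq\theta(V,E,\lceil1/c\rceil)\geq c>0$.

\emph{Step 2: choice of the constants.}
With $a$ as in Lemma \ref{lemma_Samuel}, set
\[
\kappa=\frac1{100a},\qquad T=e^{(1+\kappa)\theta}.
\]
Choose $V_0,E,A$ with $\theta(V_0,E,A)>(1-\kappa)\theta$. For $n$ in an infinite set of integers, there is a word $w_n$ with $n$ letters and total length at most $An$, relative to $V_0$, such that
\[
\ord(w_n,V_0^{\leq An}E)\geq(1-\kappa)\theta n.
\]
Let $V_1$ be the finite-dimensional space of elements of length at most $A/\kappa$ relative to $V_0$. At least $(1-\kappa)n$ letters of $w_n$ lie in $V_1$.

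Apply Corollary \ref{cor_monomials} to $V_1$, and obtain $V$, $\Delta_1,\dots,\Delta_s$ and $C$. From now on, lengths and words are relative to $V$, and $H$ is the subalgebra generated by $V$. Since $V\supset V_0$, we still have $|w_n|\leq An$. Put $E_p=V^{\leq p}E$. Choose $\sigma>1$ satisfying \eqref{eq_sigma} and
\begin{equation}\label{eq_sigma2}
\sigma^{2A+1}\leq T^\kappa.
\end{equation}
None of these choices depends on $n$.

\emph{Step 3: the seminorms.}
There is a constant $C_0$ such that
\begin{equation}\label{eq_all}
e^{\ord(w,E_p)}\leq C_0\,T^{\#w}\sigma^{|w|+p}\qquad\text{for all words }w\text{ and all }p\geq0.
\end{equation}
Indeed, let $A'$ be an integer with $\sigma^{A'}\geq e$. If $|w|+p\geq A'\#w$, the inequality follows from $\ord(w,E_p)\leq\#w$. Otherwise, since $\theta(V,E,A')\leq\theta$, we have $\ord(w,E_p)\leq(1+\kappa)\theta\,\#w$ as soon as $\#w$ is large enough. For the remaining values of $\#w$, the order is bounded.

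For each $n$ as in Step 2, define a seminorm on $U(H)$ by
\[
\|u\|=\sup_w\ e^{\ord(wu,E_{An})}\,T^{-\#w}\sigma^{-|w|},
\]
where $w$ runs over all words, including the empty one. It is finite by \eqref{eq_all} and satisfies \eqref{eq_bound}. It vanishes on the annihilator of $E_{An}$. Moreover,
\begin{equation}\label{eq_lower}
\|1\|\leq C_0\sigma^{An},\qquad\|w_n\|\geq e^{(1-\kappa)\theta n}\geq T^{(1-2\kappa)n}.
\end{equation}
We extend it to $\cU$ by Lemma \ref{lemma_extension}.

\emph{Step 4: the growth condition.}
Set $R=\lfloor\kappa n/(2s)\rfloor$. Since $r>2d$, for large $n$ we have
\[
\binom{R+r}{r}>\dim E_{An+R}\cdot\dim E_{An+2R}.
\]
Consider one of the minors $\Delta_1,\dots,\Delta_s$, given by elements $x_i,y_j\in V$. The $\binom{R+r}{r}$ ordered monomials of degree at most $R$ in the $y_j$ map $E_{An+R}$ to $E_{An+2R}$. So some non-trivial linear combination $q$ of them kills $E_{An+R}$. Its iterated commutators with at most $R$ of the $x_i$ kill $E_{An}$, which gives \eqref{eq_null}. Applying Proposition \ref{prop_Bernstein} once for each of the $s$ minors, we get
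\begin{equation}\label{eq_minors}
\|\Delta_{i_1}\cdots\Delta_{i_m}\|\leq\lambda^mT^{2sR}\|1\|\leq\lambda^mT^{\kappa n}\|1\|.
\end{equation}

\emph{Step 5: the contradiction.}
Let $n'\geq(1-\kappa)n$ be the number of letters of $w_n$ lying in $V_1$. Replace each of them by $t_z+\hat z$ and expand the product. The $t_z$ are central. So there are $p\leq n'$ and a product $g_0$ of $p$ elements $t_z$, $z\in V_1$, such that
\[
\|w_n\|\leq T^{n-n'}\,T^{(n'-p)/2}\,\sigma^{An}\,\|g_0\|.
\]
By Corollary \ref{cor_monomials} and \eqref{eq_minors}, there is $m\geq p/a-C$ with
\[
\|g_0\|\leq(T\sigma)^{p-rm}\lambda^mT^{\kappa n}\|1\|\leq T^{p-m/10+\kappa n}\sigma^n\|1\|.
\]
Now
\[
\frac{n'-p}{2}+\frac m{10}\geq\frac{n'}{10a}-C\geq9\kappa n-C.
\]
Together with the first inequality of \eqref{eq_lower} and with \eqref{eq_sigma2}, this yields
\[
\|w_n\|\leq C_0\,T^{C}\,T^{(1-7\kappa)n}.
\]
For large $n$, this contradicts the second inequality of \eqref{eq_lower}. Hence \eqref{eq_absurd} is false, and the theorem is proved.\qed

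\subsection{Proof of Corollary \ref{cor_iff}}

If the adjoint module does not have sublinear order, then $L$ is of Cartan type by Theorem \ref{thm_rec} and Proposition \ref{prop_Cartan}.

Conversely, let $L$ be dense in one of the four Cartan algebras $X=\prod_{j\geq-2}X_j$, with its standard grading. There are homogeneous elements $\bar y,\bar x,\bar z$ of degrees $-i,i,j$, with $i\in\{1,2\}$, such that
\[
(\ad\bar y)^k(\ad\bar x)^k\bar z\neq0\qquad\text{for all }k.
\]
For $W_m$, take $\partial_t,\ t^2\partial_t,\ t^3\partial_t$. For $K_m$, take the contact fields with Hamiltonians $1,t^2,t^3$, where $t$ is the variable of degree $2$. For $S_m$ and $H_m$, take the Hamiltonian fields of $p,\ pq^2,\ q^3$ in two variables $p,q$.

By density, there are $y,x,z\in L$ with these lowest terms. Then $v=(\ad x)^kz$ lies in $X_{\geq j+ik}$, while $(\ad y)^kv\notin X_{>j}$. Since $U_l\,v\subset X_{\geq j+ik-2l}$, we get $\ord(y^k,\C v)\geq k/2$. So the order is not sublinear.\qed

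\section{Gradings of finite depth}

\subsection{A vanishing lemma}

\begin{lemma}\label{lemma_vanish}
Let $L$ and an $L$-module $M$ be graded by an abelian group $G$, with components of arbitrary dimension. Let $\phi:G\to\R$ be additive, with $\phi\geq-1$ on the degrees of $L$. Let $Y\subset L$ be a finite-dimensional space, homogeneous of degree $-\alpha$, where $\phi(\alpha)>0$. If $M$ has sublinear order, then for all finite-dimensional $V\subset L$ and $E\subset M$, and every integer $A\geq1$,
\[
Y^k\,V^{\leq Ak}E=0\qquad\text{for }k\gg0.
\]
\end{lemma}

\begin{proof}
We may assume that $V$ and $E$ are graded and that $Y\subset V$. For large $k$, any $u\in Y^k$ agrees on $V^{\leq Ak}E$ with some $u'\in U_l$, where $l<k\phi(\alpha)$. The annihilator of the graded space $V^{\leq Ak}E$ is graded, so we may replace $u'$ by its component of degree $-k\alpha$. This component is zero, because $\phi\geq-l$ on the degrees of $U_l$.
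\end{proof}

\subsection{Proof of Theorem \ref{thm_weak}}

Suppose that $L$ is not of Cartan type. By Theorem \ref{thm_rec} and Proposition \ref{prop_Cartan}, every module of finite Gelfand--Kirillov dimension has sublinear order. In case (2), this contradicts Lemma \ref{lemma_vanish}.

In case (1), apply the lemma to $M=L$, graded by the eigenvalues of $\ad h$, with $Y=\C f$ and $\phi$ a small positive multiple of the real part. For every $z\in L$, we get $(\ad f)^k(\ad e)^kz=0$ for large $k$.

Let $v$ be an eigenvector of $\ad h$, with eigenvalue $\gamma$, and let $X$ be a simple quotient of $U(\fsl_2)v$. It is a lowest weight module, and its lowest vector is killed by $f^ke^k$ for large $k$. So $X$ is finite-dimensional. Hence $\gamma$ is an integer and $-\gamma$ is also an eigenvalue. Since the eigenvalues are bounded below, there are finitely many of them, a contradiction.\qed

\section{Proof of the Main Theorem}

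Let $L$, $M$ and $\ell$ be as in Theorem \ref{thm_main}. We assume that conclusion (2) fails, and we prove (1).

\subsection{Real roots}

\begin{lemma}
If $\ell$ is injective, then $L$ has real roots.
\end{lemma}

\begin{proof}
Let $\lambda\in\Supp L$. Since $L$ is simple graded, the degree zero part of $U(L)$ acts irreducibly on $L_\lambda$, and its augmentation ideal acts non-trivially. By Burnside's theorem, some product $x_1\cdots x_j$ of $j\geq1$ homogeneous elements, of total degree zero, has non-zero trace on $L_\lambda$. Choose $\lambda$ and such a product with $j$ minimal.

By minimality, the function $\tau(\mu)=\tr(x_1\cdots x_j\mid L_\mu)$ does not depend on the order of the factors. The cyclic property of the trace then gives $\tau(\mu+\deg x_i)=\tau(\mu)$. So $\lambda+\Z\deg x_i\subset\Supp L$. As $\ell$ is bounded below on $\Supp L$ and is injective, all the $x_i$ lie in $L_0$. By Engel's theorem, some element of $L_0$ is not nilpotent on $L_\lambda$.
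\end{proof}

Thus $L$ has real roots under either hypothesis. Let $\fh$ be a Cartan subalgebra of $L_0$. Decomposing the homogeneous components into generalized weight spaces, we grade $L$ and $M$ by $G=\R^N\times\fh^*$. We write $L=\bigoplus_{\gamma\in\Phi}L^\gamma$ with $L^\gamma\neq0$, so that $L^0=\fh$. For $\gamma\in G$ and $h\in\fh$, let $\gamma(h)$ be the value at $h$ of the second component of $\gamma$.

Some $\beta\in\Phi$ is non-zero on $\fh$. Otherwise $L_0=\fh$ would act nilpotently on every $L_\lambda$.

Let $\cE\subset G$ be the real span of $\Phi$, a finite-dimensional real vector space, and set
\[
\cC=\{\phi\in\cE^*\mid\phi(\gamma)\geq-1\text{ for all }\gamma\in\Phi\}.
\]
This is a closed convex set containing $0$. If it were unbounded, it would contain a ray from $0$, that is, some $\phi\neq0$ would be non-negative on $\Phi$. Then $\bigoplus_{\phi(\gamma)>0}L^\gamma$ would be a non-zero graded ideal not containing $\fh$. Hence $\cC$ is compact.

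\subsection{Reflections}

\begin{lemma}\label{lemma_integrable}
Let $\phi\in\cC$ and $\alpha,\gamma\in\Phi$, with $\phi(\alpha)>0$. Then
\[
(\ad L^{-\alpha})^k(\ad L^{\alpha})^kL^\gamma=0\qquad\text{for }k\gg0.
\]
\end{lemma}

\begin{proof}
Suppose first that $M$ has sublinear order. Its annihilator in $L$ is a graded ideal, so $M$ is faithful. Choose a finite-dimensional $E\subset M$ which is killed by no non-zero element of $L^\gamma$, and set $V=L^\alpha+L^{-\alpha}+L^\gamma$.

An element $z$ of the left hand side lies in $L^\gamma$. In $U(L)$, it is a sum of products $uvu'$ with $u\in(L^{-\alpha})^i$, $v\in V^{\leq k+1}$ and $u'\in(L^{-\alpha})^{k-i}$. Put $j=\lceil k/2\rceil$. Each such product contains $j$ consecutive factors from $L^{-\alpha}$, followed by at most $5j$ factors from $V$. By Lemma \ref{lemma_vanish}, applied to a linear extension of $\phi$ to $G$, it kills $E$ when $k$ is large. Hence $z=0$.

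Suppose now that $M$ does not have sublinear order. Any non-zero homogeneous element generates $L$ as an ideal. Since conclusion (2) fails, Theorem \ref{thm_rec} and Proposition \ref{prop_Cartan} give a non-zero homomorphism $\pi$ from $L$ onto a finite-dimensional Lie algebra. The space $\pi(L)$ is spanned by the images of finitely many root spaces, and each of these is killed by a power of $\ad L^{-\alpha}$, because $\phi\geq-1$ on $\Phi$. So $\pi\big((\ad L^{-\alpha})^kL\big)=0$ for large $k$. As $\pi$ is injective on homogeneous components, $(\ad L^{-\alpha})^kL=0$.
\end{proof}

\begin{lemma}\label{lemma_reflection}
Let $\phi\in\cC\setminus\{0\}$. There are $\alpha\in\Phi$ and $h\in\fh$ such that $\phi(\alpha)>0$, $\alpha(h)=2$, and
\[
\gamma(h)\in\Z,\qquad\gamma-\gamma(h)\alpha\in\Phi\qquad\text{for all }\gamma\in\Phi.
\]
\end{lemma}

\begin{proof}
Let $B=\bigoplus_{\phi(\gamma)\neq0}L^\gamma$. The space $B+[B,B]$ is a non-zero graded ideal, hence equals $L$. Therefore $\fh=\sum_{\phi(\alpha)>0}[L^\alpha,L^{-\alpha}]$. We can thus find $\alpha$ with $\phi(\alpha)>0$, elements $x\in L^\alpha$ and $y\in L^{-\alpha}$, and $\beta\in\Phi$, such that $h=[x,y]$ satisfies $\beta(h)\neq0$.

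Let $\fs^\pm$ be the subalgebra generated by $L^{\pm\alpha}$. Then $\fs=\fs^-\oplus\fh\oplus\fs^+$ is a subalgebra. Given $\gamma\in\Phi$, take $0\neq v\in L^\gamma$, and let $X$ be the quotient of $U(\fs)v$ by a maximal proper graded submodule. Then $X^\gamma\neq0$. The degrees of $X$ lie in $(\gamma+\Z\alpha)\cap\Phi$, so there is a lowest one, say $\gamma_0$.

By the Poincar\'e--Birkhoff--Witt theorem, $X^{\gamma_0+k\alpha}=(L^\alpha)^kX^{\gamma_0}$. If this space is non-zero, it generates $X$, and hence it is not killed by $(L^{-\alpha})^k$. By Lemma \ref{lemma_integrable}, $X$ is finite-dimensional.

The commutator $h$ has trace zero on $X$. Taking $\gamma=\beta$, we see that $\alpha(h)\neq0$. We rescale $x$ so that $\alpha(h)=2$.

Return to an arbitrary $\gamma$. The homogeneous components of $X$ are now the generalized eigenspaces of $h$, so $X$ is a simple module. The image $\bar\fs$ of $\fs$ in $\mathfrak{gl}(X)$ is therefore reductive. The image $\bar\fh$ of $\fh$ is nilpotent, and it is the generalized kernel of $\ad h$ in $\bar\fs$. So it is a Cartan subalgebra.

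The roots of $\bar\fs$ are multiples of $\alpha$, and $\fs^\pm$ is generated in degree $\pm\alpha$. Hence $[\bar\fs,\bar\fs]$ is either zero or a copy of $\fsl_2$ with roots $\pm\alpha$. The image of $h$ lies in $\bar\fh\cap[\bar\fs,\bar\fs]$, so it is zero in the first case and the coroot in the second. In both cases, $\gamma(h)$ is an integer and $\gamma-\gamma(h)\alpha$ is a degree of $X$.
\end{proof}

\subsection{End of the proof}

For $\alpha$ and $h$ as in Lemma \ref{lemma_reflection}, the map $s(\gamma)=\gamma-\gamma(h)\alpha$ is a linear involution of $\cE$ which preserves $\Phi$. Its transpose preserves $\cC$, and
\begin{equation}\label{eq_reflection}
\phi(\gamma)-\phi(s\gamma)=\phi(\alpha)\,\gamma(h).
\end{equation}
In particular, $\phi\circ s\neq\phi$. So every non-zero point of $\cC$ is moved by a linear symmetry of $\cC$.

Consider the barycenter of the compact convex set $\cC$, taken with respect to the Lebesgue measure of its affine span. It is fixed by all linear symmetries of $\cC$, so it equals $0$. Therefore $0$ lies in the relative interior of $\cC$.

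Regard $\ell$ as a non-zero element of $\cE^*$, through the projection to $\R^N$. A positive multiple $\phi$ of $\ell$ belongs to $\cC$. Since $0$ is a relative interior point, $-\varepsilon\phi\in\cC$ for some $\varepsilon>0$. Thus $\ell$ is bounded on $\Supp L$.

Finally, apply Lemma \ref{lemma_reflection} to this $\phi$. By \eqref{eq_reflection}, the integers $\gamma(h)$, $\gamma\in\Phi$, are bounded, and one of them equals $2$. So the generalized eigenspaces of $\ad h$ form a non-trivial finite $\Z$-grading of $L$. This is conclusion (1).\qed

\begin{thebibliography}{AM}

\bibitem[AM]{AM} N.~Andruskiewitsch and O.~Mathieu, \emph{Noetherian enveloping algebras of simple graded Lie algebras}, arXiv:2405.15235.

\bibitem[BI]{BI} Y.~Billig and K.~Iohara, \emph{Classification of simple cuspidal modules over a lattice Lie algebra of Witt type}, arXiv preprint, 2018.

\bibitem[C]{C} \'E.~Cartan, \emph{Les groupes de transformations continus, infinis, simples}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1909), 93--161.

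\bibitem[Co]{Co} S.~C.~Coutinho, \emph{A primer of algebraic $D$-modules}, Cambridge University Press, 1995.

\bibitem[G]{G} V.~Guillemin, \emph{Infinite dimensional primitive Lie algebras}, J. Differential Geom. \textbf{4} (1970), 257--282.

\bibitem[HS]{HS} C.~Huneke and I.~Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge University Press, 2006.

\bibitem[IM]{IM} K.~Iohara and O.~Mathieu, \emph{Classification of simple Lie algebras on a lattice}, Proc. London Math. Soc. \textbf{106} (2013), 508--564.

\bibitem[K]{K} V.~G.~Kac, \emph{Simple irreducible graded Lie algebras of finite growth}, Math. USSR-Izv. \textbf{2} (1968), 1271--1311.

\bibitem[L]{La} S.~Lang, \emph{Hilbert's Nullstellensatz in infinite-dimensional space}, Proc. Amer. Math. Soc. \textbf{3} (1952), 407--410.

\bibitem[M1]{M1} O.~Mathieu, \emph{Classification of simple graded Lie algebras of finite growth}, Invent. Math. \textbf{108} (1992), 455--519.

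\bibitem[M2]{M2} O.~Mathieu, \emph{Weakly Noetherian Lie algebras and the Sierra--Walton conjecture}, arXiv:2605.18116.

\bibitem[M3]{M3} O.~Mathieu, \emph{On simple Lie algebras of GK-dimension one}, arXiv:2612.48864.

\bibitem[PS]{PS} A.~V.~Petukhov and S.~J.~Sierra, \emph{The Poisson spectrum of the symmetric algebra of the Virasoro algebra}, Compos. Math. \textbf{159} (2023), 933--984.

\bibitem[S]{S} A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.

\bibitem[W]{W} B.~Yu.~Weisfeiler, \emph{Infinite-dimensional filtered Lie algebras and their connection with graded Lie algebras}, Funct. Anal. Appl. \textbf{2} (1968), 88--89.

\bibitem[Z]{Z} E.~I.~Zelmanov, \emph{Lie algebras with a finite gradation}, Math. USSR-Sb. \textbf{52} (1985), 347--385.

\end{thebibliography}

\end{document}
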